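# Higher integrability and absolute continuity for linear growth minimizers under constant rank constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that local minimizers of $\mu$-elliptic linear growth functionals under a constant rank differential constraint belong to $L^p_{\rm loc}$ for some $p>1$ if $\mu<1+\frac2k$. The integer $k$ is read off from the symbol of the constraint, and the bound is optimal for every $k\le n-1$. No boundedness of minimizers is assumed. For $\mathbb C$-elliptic operators $\mathbb A$ of any order $m$ and in any dimension, this gives $W^{m,p}_{\rm loc}$-regularity for $\mu<3$. We also show that $\mathbb Au$ has no singular part for $\mu=3$, which includes the area-type integrand.

## 1. Introduction

### 1.1. Aim and scope

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$, and let $\mathbb A=\sum_{|\alpha|=m}\mathbb A_\alpha\partial^\alpha$, $m\geq1$, be a constant coefficient operator between finite dimensional Euclidean spaces $V$ and $W$. We study minimizers of
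$$\int_\Omega f(\mathbb Au)\,dx,\qquad u\colon\Omega\to V,\tag{1.1}$$
where $f\colon W\to\mathbb R$ is convex and, for some $0<\gamma\le\Gamma$,
$$\gamma|z|\le f(z)\le\Gamma(1+|z|)\qquad\text{for all }z\in W.\tag{1.2}$$
Examples are the symmetric gradient and its trace-free part in plasticity, the Hessian in plate theory, and the exterior derivative in nonlinear Hodge theory.

Under (1.2), minimizing sequences may concentrate, so for a minimizer $\mathbb Au$ is a priori only a measure. By Ornstein's non-inequality [Or], $\nabla^mu$ need not even be a measure. The basic regularity question is how much ellipticity of $f$ excludes a singular part and makes $\nabla^m u$ integrable.

For the full gradient, the threshold for excluding a singular part is known. For general operators, the available range of ellipticity is much smaller and shrinks with the dimension. We determine the threshold in terms of the dimension of the sets on which the operator allows concentration.

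### 1.2. Constraints and generalised minimizers

Throughout, $\mathscr A$ is a second homogeneous constant coefficient operator, acting on $W$-valued maps, whose symbol satisfies
$$\operatorname{im}\mathbb A(\xi)=\ker\mathscr A(\xi)\qquad\text{for all }\xi\in\mathbb R^n\setminus\{0\}.\tag{1.3}$$
Both symbols then have constant rank. Every elliptic $\mathbb A$ admits such an $\mathscr A$ [VS], and every constant rank $\mathscr A$ admits such an $\mathbb A$ [Ra]. We may therefore treat (1.1) and minimization among $\mathscr A$-free fields together.

For a $W$-valued Radon measure with Lebesgue decomposition $v=a\mathscr L^n+v^s$, put
$$f(v):=f(a)\mathscr L^n+f^\infty\Big(\frac{dv^s}{d|v^s|}\Big)|v^s|,\qquad f^\infty(z):=\lim_{t\to\infty}\frac{f(tz)}t .$$

**Definition 1.1 (Local minimizers).** A $W$-valued Radon measure $v$ on $\Omega$ with $\mathscr Av=0$ is a *local minimizer* if
$$f(v)(U)\le f(v+\mathbb A\varphi)(U)$$
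whenever $U\Subset\Omega$ is open, $\varphi\in W^{m-1,1}(\Omega;V)$ has compact support in $U$, and $\mathbb A\varphi$ is a measure.

In particular, this applies to $v=\mathbb Au$ for every solution $u$ of the relaxed Dirichlet problem for (1.1), as considered in [BDG].

### 1.3. $\mu$-ellipticity and previous results

For $\mu>1$, an integrand $f\in C^2(W)$ is *$\mu$-elliptic* if there are $0<\lambda\le\Lambda$ such that
$$\lambda(1+|z|)^{-\mu}|\zeta|^2\le\nabla^2f(z)[\zeta,\zeta]\le\Lambda(1+|z|)^{-1}|\zeta|^2\qquad\text{for all }z,\zeta\in W.\tag{1.4}$$
The area-type integrand $\sqrt{1+|z|^2}$ is $3$-elliptic.

For the full gradient, $W^{1,1}$-regularity in the range $\mu\le3$ was obtained under boundedness hypotheses by Bildhauer [Bi] and by Beck and Schmidt [BS]. Fussangel, Gmeineder and Nguyen [FGN] recently removed these hypotheses by a slicing argument, and Gmeineder [Gm2] showed that the result fails for every $\mu>3$. For $n\ge3$, higher integrability without lower order hypotheses has been known for $\mu<1+\frac2n$; see the discussion in [FGN].

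For the symmetric gradient, Sobolev regularity is due to Gmeineder and Kristensen [GK] for $\mu<1+\frac1n$ and to Gmeineder [Gm1] for $\mu<1+\frac2n$. Beck, Eitler and Gmeineder [BEG] proved it for locally bounded minimizers and $\mu\le3$. The last two results rest on weighted second order estimates, in which identities particular to the symmetric gradient eliminate the full gradient.

An operator is *$\mathbb C$-elliptic* if $\mathbb A(\xi)$ is injective on the complexification of $V$ for all $\xi\in\mathbb C^n\setminus\{0\}$. For this class, Wozniak [Wo] proved Sobolev regularity if $\mu<1+\frac1n$. Eitler and Lewintan [EL] reached $\mu<2$ for first order planar operators induced by a projection. They point out that the existing second order method gives no access to general $\mathbb C$-elliptic operators in all dimensions. For constant rank constraints, partial regularity is available [ILR], but we know of no higher integrability theorem.

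## 2. Main results and strategy of proof

The relevant invariant comes from the hierarchy of wave cones of Arroyo-Rabasa, De Philippis, Hirsch and Rindler [ADHR].

**Definition 2.1 (Index).** The *index* of $\mathscr A$ is the least $k\in\{1,\dots,n\}$ with the following property. For every $w\in W\setminus\{0\}$ there is a linear subspace $\pi\subset\mathbb R^n$ of codimension $k$ such that $\mathscr A(\xi)w\ne0$ for all $\xi\in\pi\setminus\{0\}$.

If $\mathbb A$ is $\mathbb C$-elliptic, the index is $1$ (Lemma 6.1). If $\bigcap_{\xi\neq0}\operatorname{im}\mathbb A(\xi)=\{0\}$, that is, if $\mathbb A$ is canceling, the index is at most $n-1$.

By the *case of $k$-forms*, $1\le k\le n-1$, we mean that $W=\Lambda^k\mathbb R^n$ and that $\mathbb A$, $\mathscr A$ are exterior derivatives. Here the index is $k$, because $\{\xi:\xi\wedge w=0\}$ is a subspace of dimension at most $k$, with equality for simple $w\neq0$. The choice $k=n-1$ corresponds to divergence-free fields.

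**Theorem 2.2 (Main theorem).** *Let $\mathbb A,\mathscr A$ satisfy (1.3), and let $k$ be the index. Let $f$ satisfy (1.2) and (1.4), and let $v=a\mathscr L^n+v^s$ be a local minimizer.*

(a) *If $\mu<1+\frac2k$, then $v^s=0$ and $a\in L^p_{\rm loc}(\Omega;W)$ for some $p=p(\mathbb A,\mathscr A,\gamma,\Gamma,\mu)>1$. With $C$ depending also on $\lambda$ and $\Lambda$, we have*
$$R^{-n}\int_{B_R(x_0)}|a|^p\,dx\le C\big(1+R^{-n}|v|(B_{8R}(x_0))\big)^2\qquad\text{whenever }B_{8R}(x_0)\Subset\Omega.$$

(b) *If $\mu=1+\frac2k$, then $v^s=0$, provided that $k=1$ or that we are in the case of $k$-forms.*

**Theorem 2.3 (Optimality).** *Let $1\le k\le n-1$ and $\mu>1+\frac2k$. In the case of $k$-forms, there are a smooth $f$ with (1.2) and (1.4) and a local minimizer on a ball whose singular part is a nonzero multiple of $\mathscr H^{n-k}$ restricted to an $(n-k)$-plane. For $n\ge3$ and $\mu>3$, the same holds with $k=1$ for the symmetric and the trace-free symmetric gradient.*

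For the gradient, Theorem 2.3 is due to Gmeineder [Gm2]. For closed $k$-forms, the two theorems show that $\mu\le1+\frac2k$ is exactly the range in which singular parts are always absent.

**Corollary 2.4.** *Let $\mathbb A$ be $\mathbb C$-elliptic of order $m$, and let $f$ satisfy (1.2) and (1.4). Let $u\in L^1_{\rm loc}(\Omega;V)$ be such that $\mathbb Au$ is a local minimizer.*

(a) *If $\mu<3$, then $u\in W^{m,p}_{\rm loc}(\Omega;V)$ for some $p>1$.*

(b) *If $\mu=3$, then $\mathbb Au\in L^1_{\rm loc}(\Omega;W)$.*

*The conclusion of* (a) *also holds for every elliptic $\mathbb A$ if $\mu<1+\frac2n$, and for every elliptic and canceling $\mathbb A$ if $\mu<1+\frac2{n-1}$.*

To our knowledge, part (a) is new even for the full gradient when $n\ge3$ and $1+\frac2n\le\mu<3$. Part (b) shows, for instance, that minimizers of $\int\sqrt{1+|\nabla^2u|^2}\,dx$ belong to $W^{2,1}_{\rm loc}$. The borderline questions that we do not settle are listed in Remark 4.8. We now describe the proof.

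**(a) Working with the minimizer itself.** We use no viscosity approximation, so non-uniqueness plays no role. The stress $\sigma=\nabla f(a)$ is paired with $v$ by mollification, as in Anzellotti [An]. Comparing $\sigma$ with its translates yields a nonnegative quantity $G(h)$, which replaces the weighted second order integral and also sees $v^s$.

**(b) Commutators in place of algebraic identities.** Localising $G(h)$ produces a singular integral of $v$, which is not controlled in $L^1$. We estimate it one frequency at a time, by a commutator argument of the kind used in compensated compactness. Each frequency is controlled by $G$ at the corresponding scale. The resulting recursion gives $G(h)\lesssim h^2\log^2h$ for every operator.

**(c) Density bounds in place of boundedness.** On most cubes, the polar of $v$ is almost constant. On such cubes, minimality and the constraint prevent mass from concentrating below dimension $n-k$. The remaining cubes satisfy a Carleson packing condition. Martingales were used for dimension estimates of constrained measures by Ayoush, Stolyarov and Wojciechowski [ASW].

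**(d) The threshold.** By (b), the density $|a|$ is roughly at least $r^{-2/(\mu-1)}$ within distance $r$ of a typical point of concentration. By (c), it is roughly at most $r^{-k}$ there. These bounds are incompatible if $\mu<1+\frac2k$. For $k=1$ and $\mu=3$, the logarithmic loss in (b) is just small enough.

**Structure of the paper.** Section 3 contains auxiliary results. Theorem 2.2 is proved in Section 4 and Theorem 2.3 in Section 5. Corollary 2.4 is derived in the appendix.

## 3. Preliminaries

### 3.1. Notation

We write $B_r=B_r(0)$, and $|E|$ for the Lebesgue measure of $E$. Fix a radial $\rho\in C_c^\infty(B_2)$ with $\rho\ge0$, $\int\rho=1$ and $\inf_{B_1}\rho>0$. Put $\rho_h=h^{-n}\rho(\cdot/h)$ and $g_h=\rho_h*g$.

Convexity and (1.2) give $|\nabla f|\le\Gamma$. Constants $c,C>0$ may depend on the operators and on $\gamma,\Gamma,\lambda,\Lambda,\mu$, unless stated otherwise.

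### 3.2. Fourier multipliers

Let $P(\xi)$ be the orthogonal projection onto $\operatorname{im}\mathbb A(\xi)$. By constant rank, the Moore–Penrose inverses $\mathbb A^\dagger(\xi)$ and $\mathscr A^\dagger(\xi)$ are smooth and homogeneous away from the origin. By (1.3),
$$P(\xi)=\mathbb A(\xi)\mathbb A^\dagger(\xi)=\mathbb A^\dagger(\xi)^*\mathbb A(\xi)^*,\qquad I-P(\xi)=\mathscr A^\dagger(\xi)\mathscr A(\xi).\tag{3.1}$$
Fix a radial $\psi_0\in C^\infty_c(\mathbb R^n)$ that equals $1$ near the origin, and put $\psi_j(\xi)=\psi_0(2^{-j}\xi)-\psi_0(2^{1-j}\xi)$ for $j\geq1$.

**Lemma 3.1.** *Let $j\ge1$. Let $b$ be a real, even symbol supported in $\operatorname{spt}\psi_j$, with $\|b(2^j\cdot)\|_{C^N}\le C_N\kappa$ for all $N$. Let $K'$ and $K$ be the kernels of $bP$ and $b(I-P)$. They are even, take symmetric values, and satisfy*
$$|K'(z)|+|K(z)|\le C_N\kappa\,2^{jn}(1+2^j|z|)^{-N}\qquad\text{for all }N.\tag{3.2}$$
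*If $\tau\in L^\infty(\mathbb R^n;W)$ and a finite measure $\nu$ satisfy $\mathbb A^*\tau=0$ and $\mathscr A\nu=0$ in $B_3$, then*
$$\sup_{B_1}|K'*\tau|\le C\kappa4^{-j}\|\tau\|_\infty,\qquad\sup_{B_1}|K*\nu|\le C\kappa4^{-j}|\nu|(\mathbb R^n).\tag{3.3}$$

*Proof.* The symbols are even and symmetric, and (3.2) follows by scaling. By (3.1), $K'*\tau=L*\mathbb A^*\tau$ for a kernel $L$ which, with its derivatives, obeys (3.2) up to fixed powers of $2^j$.

For $x\in B_1$, we may multiply $L(x-\cdot)$ by a smooth function that vanishes on $B_2$ and equals $1$ near $\mathbb R^n\setminus B_3$. Integration by parts and the decay of $L$ then give the first bound in (3.3). The second bound follows in the same way. ∎

### 3.3. Constrained measures

The next lemma is a form of the projection principle behind [RW, ADHR].

**Lemma 3.2.** *Let $\nu\ge0$ be a Radon measure near $x$, and suppose that $\mathscr A(w\nu)=0$ for a constant $w\ne0$. Then $\nu(B_r(x))=O(r^{n-k})$ as $r\searrow0$.*

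*Proof.* Choose $\pi$ for $w$ as in Definition 2.1. The measure $\nu$ is annihilated by the scalar operator with symbol $|\mathscr A(\xi)w|^2$. Its wave front set therefore contains no direction in $\pi$ [Hö, Thm. 8.3.1].

Let $\chi\ge0$ be a cut-off function equal to $1$ near $x$. Then $\widehat{\chi\nu}$ decays rapidly on $\pi$. Hence the orthogonal projection of $\chi\nu$ onto $\pi$ has a bounded density, and the claim follows. ∎

In the critical case only, we use the following result.

**Theorem 3.3** ([ADHR, Cor. 1.4]). *If $\mathscr A$ has index $k<n$, every Radon measure $v$ with $\mathscr Av=0$ satisfies $|v|\ll\mathscr H^{n-k}$.*

### 3.4. Convexity bounds

Put $D(z,z'):=f(z)-f(z')-\nabla f(z')\cdot(z-z')\ge0$.

**Lemma 3.4.** *For all $z,z'\in W$, we have*
$$D(z,z')\ge c(1+|z|)\,|\nabla f(z)-\nabla f(z')|^2 .$$
*If $|z|\ge2(1+|z'|)$, then also $D(z,z')\ge c|z|(1+|z'|)^{1-\mu}$.*

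*Proof.* Let $g=\nabla f(z)-\nabla f(z')$ and $t=(1+|z|)\min\{\frac1{4\Gamma},\frac1{2\Lambda}\}$. Since $|g|\le2\Gamma$, we have $\nabla^2f\le2\Lambda/(1+|z|)$ on the segment from $z$ to $z-tg$. Taylor's formula gives
$$0\le D(z-tg,z')\le D(z,z')-\tfrac t2|g|^2,$$
which is the first claim.

For the second, put $H=1+|z'|$. Then $|z-z'|\ge|z|/2\ge H$, and (1.4) yields
$$D(z,z')\ge\lambda(2H)^{-\mu}\int_0^H(|z-z'|-t)\,dt\ge c|z|H^{1-\mu}.\qquad∎$$

## 4. Integrability and the proof of Theorem 2.2

Let $v=a\mathscr L^n+v^s$ be a local minimizer. The class of local minimizers is invariant under translations and under the dilations that send $a$ to $a(R\,\cdot)$. We may thus assume $B_4\Subset\Omega$. Put
$$\mathfrak m:=\mathscr L^n+|v|,\qquad M:=\mathfrak m(B_4),\qquad\sigma:=\nabla f(a),\qquad\theta:=\sigma\cdot a-f(a).$$
Then $|\sigma|\le\Gamma$ and $-\Gamma\le\theta\le\Gamma|a|$.

Let $\tilde\sigma$ and $\tilde v$ be the restrictions of $\sigma$ and $v$ to $B_4$, extended by zero. Fix $\zeta\in C_c^\infty(B_1;[0,1])$ with $\zeta=1$ on $B_{1/2}$, and let $\eta=\zeta^2$.

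### 4.1. The stress

**Lemma 4.1.** *We have $\mathbb A^*\sigma=0$ in $\Omega$, and*
$$\int\eta\,df(v)+\int\eta\theta\,dx\le\liminf_{\varepsilon\searrow0}\int\eta\,\sigma_\varepsilon\cdot dv.\tag{4.1}$$

*Proof.* Smooth variations do not change $v^s$, and so they give $\mathbb A^*\sigma=0$. To prove (4.1), define
$$u:=\sum_{j\ge1}(\mathrm i^{-m}\psi_j\mathbb A^\dagger)(D)\tilde v .$$
The derivatives of order $l$ of the $j$-th term have $L^1$-norm at most $C2^{j(l-m)}M$. Hence $u\in W^{m-1,1}(\mathbb R^n;V)$. Moreover,
$$\tilde v-\mathbb Au=\psi_0(D)\tilde v+\sum_{j\ge1}\big(\psi_j(I-P)\big)(D)\tilde v,$$
and by (3.3) this is a bounded function on $B_1$. By the Leibniz rule, $\varphi=\eta(u_\varepsilon-u)$ therefore satisfies
$$\mathbb A\varphi=\eta(v_\varepsilon-v)+e^\varepsilon,\qquad e^\varepsilon\to0\ \text{ in }L^1\text{ as }\varepsilon\searrow0.$$

For $0<t<1$, the singular part of $v+t\mathbb A\varphi$ is $(1-t\eta)v^s$. Differentiating the energy at $t=0$ from the right, we obtain
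$$0\le\int\sigma\cdot\big(\eta(v_\varepsilon-a)+e^\varepsilon\big)dx-\int\eta f^\infty\Big(\frac{dv^s}{d|v^s|}\Big)d|v^s|.$$
Now $\sigma\cdot a=f(a)+\theta$. Since $|(\eta\sigma)_\varepsilon-\eta\sigma_\varepsilon|\le C\varepsilon$, we also have
$$\Big|\int\eta\,\sigma\cdot v_\varepsilon\,dx-\int\eta\,\sigma_\varepsilon\cdot dv\Big|\le C\varepsilon M.\tag{4.2}$$
This gives (4.1). ∎

### 4.2. A commutator estimate

For $r>0$ and $0<\varepsilon<h\le1$, define
$$\operatorname{osc}(x,r):=\frac1{|B_r|^2}\int_{B_r(x)}\int_{B_r(x)}|\tilde\sigma(y)-\tilde\sigma(y')|\,dy\,dy',\qquad\omega(r):=\int\zeta(x)\operatorname{osc}(x,r)\,d\mathfrak m(x),$$
$$I(\varepsilon,h):=\int\eta\,(\sigma_\varepsilon-\sigma_h)\cdot dv .$$
Note that $\omega(r)\le2\Gamma M$.

**Lemma 4.2.** *With $\kappa_j:=\min\{1,4^jh^2\}$ and $C=C(\mathbb A,\mathscr A,\Gamma)$, we have*
$$|I(\varepsilon,h)|\le C\sum_{j\ge0}\kappa_j\Big(4^{-j}M+2^{-j}\sum_{i=0}^j8^{-i}\omega(2^{i-j})\Big).\tag{4.3}$$
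*In particular, $|I(\varepsilon,h)|\le ChM$.*

*Proof.* Let $b_j(\xi)=(\hat\rho(\varepsilon\xi)-\hat\rho(h\xi))\psi_j(\xi)$. The function $\hat\rho$ is even and of Schwartz class, so $\|b_j(2^j\cdot)\|_{C^N}\le C_N\kappa_j$. We have
$$I(\varepsilon,h)=\sum_{j\ge0}\int\eta\,b_j(D)\tilde\sigma\cdot d\tilde v,$$
and the term $j=0$ is at most $C\kappa_0M$ in modulus.

For $j\ge1$, let $K_j'$ and $K_j$ be the kernels of Lemma 3.1 for $b=b_j$. By (3.3), both
$$\int\eta\,(K'_j*\tilde\sigma)\cdot d\tilde v\qquad\text{and}\qquad\int\eta\,\tilde\sigma\cdot(K_j*\tilde v)\,dy$$
are bounded by $C\kappa_j4^{-j}M$. Since $K_j$ is even and symmetric, the $j$-th term equals, up to this error,
$$\iint(\eta(x)-\eta(y))\,K_j(x-y)\tilde\sigma(y)\,dy\cdot d\tilde v(x).$$
By (3.2), replacing $\eta(x)-\eta(y)$ by $\nabla\eta(x)\cdot(x-y)$ causes another error of the same size.

The kernels $z_lK_j(z)$ have integral zero, because $b_j$ vanishes near the origin. We may therefore subtract from $\tilde\sigma$ its mean over $B_{2^{-j}}(x)$. The mean deviation of $\tilde\sigma$ from this value on $B_{2^{i-j}}(x)$ is at most $2^{in}\operatorname{osc}(x,2^{i-j})$. Decomposing into annuli and using (3.2) with large $N$, we find
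$$|(z_lK_j)*\tilde\sigma|(x)\le C\kappa_j2^{-j}\sum_{i\ge0}8^{-i}\operatorname{osc}(x,2^{i-j}).$$
We integrate this against $|\nabla\eta|\,d|v|\le C\zeta\,d\mathfrak m$. The terms with $i>j$ contribute at most $C\kappa_j4^{-j}M$, and (4.3) follows. The last claim holds because $\sum_j\kappa_j2^{-j}\le Ch$. ∎

**Corollary 4.3 (Caccioppoli inequality).** *If $B_{4R}(x_0)\Subset\Omega$ and $0<h\le1$, then, with $C=C(\mathbb A,\mathscr A,\gamma,\Gamma)$,*
$$\mathfrak m(B_{R/2}(x_0))\le C\int_{B_R(x_0)}(1+|v_{hR}|)\,dx+Ch\,\mathfrak m(B_{4R}(x_0)).\tag{4.4}$$

*Proof.* We may assume $x_0=0$ and $R=1$. The left-hand side of (4.1) is at least $\gamma|v|(B_{1/2})-\Gamma|B_1|$. By Lemma 4.2 and (4.2), its right-hand side is at most $\int\eta\,\sigma\cdot v_h\,dx+ChM$. ∎

### 4.3. A degenerate second order estimate

Let $S$ be a Lebesgue null Borel set carrying $v^s$, and let $e=dv^s/d|v^s|$. For $z'\in W$, put
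$$\mathcal D(x,z'):=\begin{cases}D(a(x),z')/(1+|a(x)|)&\text{if }x\notin S,\\ f^\infty(e(x))-\nabla f(z')\cdot e(x)&\text{if }x\in S.\end{cases}$$
The second expression is the limit of $D(z,z')/(1+|z|)$ along $z=te(x)$, $t\to\infty$. Lemma 3.4 thus gives, for $\mathfrak m$-a.e. $x$ and all $z',z''\in W$,
$$\mathcal D(x,z')+\mathcal D(x,z'')\ge c\,|\nabla f(z')-\nabla f(z'')|^2,\tag{4.5}$$
$$\mathcal D(x,z')\ge c\,(1+|z'|)^{1-\mu}\qquad\text{if }x\in S\text{ or }|a(x)|\ge2(1+|z'|).\tag{4.6}$$
For $0<h\le1$, we define
$$G(h):=\iint\eta(x)\,\rho_h(x-y)\,\mathcal D(x,a(y))\,dy\,d\mathfrak m(x).$$

**Proposition 4.4.** *Let $\ell_J:=1$ in the case of $k$-forms, and $\ell_J:=1+J$ otherwise. Then*
$$G(2^{-J})\le CM\,4^{-J}\ell_J^2\qquad\text{for all integers }J\ge0.$$

*Proof.* *Step 1. Two bounds for $G$.* Expanding the definition of $\mathcal D$ gives
$$G(h)=\int\eta\,df(v)+\int\eta_h\theta\,dx-\int\eta\,\sigma_h\cdot dv .$$
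Since $|\eta_h-\eta|\le Ch^2$, Lemma 4.1 implies
$$G(h)\le Ch^2M+\sup_{0<\varepsilon<h}|I(\varepsilon,h)|.\tag{4.7}$$
On the other hand, (4.5) and the Cauchy–Schwarz inequality yield $\omega(h)^2\le CM\,G(h)$. In terms of
$$g_j:=4^jG(2^{-j})/M,\qquad q_j:=2^j\omega(2^{-j})/M,$$
we therefore have $q_j^2\le Cg_j$, as well as the trivial bound $q_j\le C2^j$.

*Step 2. General operators.* By (4.3) and (4.7),
$$g_J\le C\sum_{j\ge0}\min\{1,4^{J-j}\}\Big(1+\max_{l\le j}q_l\Big).$$
For $\tau>0$, put $w_j=1+j+\tau2^j$ and $\Sigma=\sup_jq_j/w_j$. The trivial bound shows that $\Sigma<\infty$. Since $w_J\ge1$, we get
$$g_J\le C(1+\Sigma)\big((1+J)^2+\tau2^J\big)\le C(1+\Sigma)w_J^2 .$$
Hence $\Sigma^2\le C(1+\Sigma)$, and $\Sigma$ is bounded independently of $\tau$. Letting $\tau\searrow0$ gives $g_J\le C(1+J)^2$.

*Step 3. The case of $k$-forms.* Let $h=2^{-J}$ with $J\ge1$. The function $\rho_\varepsilon-\rho_h$ is radial and has integral zero. So there is a smooth radial $\Phi$, supported in $\overline B_{2h}$, with
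$$-\Delta\Phi=\rho_\varepsilon-\rho_h,\qquad|\nabla\Phi(y)|\le C|y|^{1-n}.$$
Since $d^*\sigma=0$, we have $\sigma_\varepsilon-\sigma_h=d^*d(\Phi*\sigma)$ in $B_1$. Since $v$ is closed, it follows that
$$I(\varepsilon,h)=\int d(\Phi*\sigma)\cdot(d\eta\wedge v).$$
The kernel $\nabla\Phi$ has integral zero on each dyadic annulus. Consequently $|I(\varepsilon,h)|\le C\sum_{j\ge J-1}2^{-j}\omega(2^{-j})$, and (4.7) gives
$$g_J\le C+C\sum_{j\ge J-1}4^{J-j}q_j .$$
We know that $g_0\le C$. The argument of Step 2, now with $w_j=1+\tau2^j$, yields $g_J\le C$. ∎

### 4.4. Density bounds

Fix $\beta\in(0,1)$. In this subsection, constants depend only on $\beta$, the operators, $\gamma$ and $\Gamma$.

For a half-open cube $Q\Subset\Omega$, put $w_Q:=v(Q)/\mathfrak m(Q)$, so that $|w_Q|\le1$. We call $Q$ *$N$-balanced* if
$$\sum_{Q'}\mathfrak m(Q')\,|w_{Q'}-w_Q|^2\le\frac{\mathfrak m(Q)}N ,$$
where $Q'$ runs through the $2^{nN}$ dyadic subcubes of $Q$ of generation $N$.

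**Lemma 4.5.** *There is $N\in\mathbb N$ with the following property. Let $Q$ be $N$-balanced with side length $\ell$, and let $B_{\ell/6}(x)\subset Q$. Then for some $i\in\{1,\dots,N\}$,*
$$\mathfrak m\big(B_{\sqrt n\,2^{-i}\ell}(x)\big)\le2^{-i(n-k-\beta)}\mathfrak m(Q),$$
*and this ball is contained in $Q$.*

*Proof.* Suppose that the claim fails for every $N$, with minimizers and integrands that may depend on $N$. Rescale the cubes to $Q=[0,1)^n$ and divide the measures by $\mathfrak m(Q)\geq1$. We obtain $\mathscr A$-free measures $v^N$ and measures
$$\mathfrak m^N=c_N\mathscr L^n+|v^N|,\qquad c_N\le1,\qquad\mathfrak m^N(Q)=1,$$
together with points $x_N$ and vectors $w^N=v^N(Q)$.

Along a subsequence, $x_N\to x$ and $w^N\to w$, while $v^N\to v^\infty$ and $\mathfrak m^N\to\mathfrak m^\infty$ weakly* in the open cube. The failure of the claim gives
$$\mathfrak m^\infty\big(B_{\sqrt n\,2^{1-i}}(x)\big)\ge2^{-i(n-k-\beta)}\qquad\text{for all large }i.\tag{4.8}$$
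For every test function $\phi$, balancedness implies
$$\Big|\int\phi\,d(v^N-w^N\mathfrak m^N)\Big|\le N^{-1/2}\|\phi\|_\infty+C2^{-N}\|\nabla\phi\|_\infty .$$
Thus $v^\infty=w\,\mathfrak m^\infty$, and this measure is $\mathscr A$-free.

If $w\ne0$, Lemma 3.2 gives $\mathfrak m^\infty(B_r(x))=O(r^{n-k})$, which contradicts (4.8).

If $w=0$, then $v^\infty=0$. In the normalised form of (4.4), we let $N\to\infty$ and then $h\searrow0$. This gives $\mathfrak m^\infty(B_{R/2}(x))\le CR^n$ for small $R$, which again contradicts (4.8). ∎

**Proposition 4.6.** *Let $T(x):=\sup_{0<r\le1}r^{k+\beta-n}\,\mathfrak m(B_r(x))$. There is $\delta\in(0,1)$ such that*
$$\mathfrak m(\{x\in B_{1/2}:T(x)>t\})\le CM^2t^{-\delta}\qquad\text{for all }t>0.$$

*Proof.* Take $N$ from Lemma 4.5. We use the $2^n$ translates of the standard dyadic grid by the vectors in $\{0,\frac13\}^n$. For every $x$ and $j\ge0$, one of these grids has a cube $Q$ of side length $2^{-j}$ with $B_{2^{-j}/6}(x)\subset Q$.

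Put $r_j=\sqrt n\,2^{-j}$, and let $j_0$ be the least index with $r_{j_0}\le1$. For $x\in B_{1/2}$, let $\mathsf n(x)$ be the number of cubes in these grids that contain $x$, have side length at most $2^{-j_0}$, and are not $N$-balanced.

*Step 1. Packing.* Fix one grid and a cube $Q_0\subset B_4$ in it. The vectors $w_Q$, $Q\subset Q_0$, form a martingale with respect to $\mathfrak m$, and it is bounded by $1$. Orthogonality of its increments gives
$$\sum_{Q\subset Q_0}\sum_{Q'}\mathfrak m(Q')|w_{Q'}-w_Q|^2\le N\mathfrak m(Q_0).$$
So the unbalanced cubes in $Q_0$ have total measure at most $N^2\mathfrak m(Q_0)$.

Consider the cubes that are the $2N^2$-th unbalanced cube in their chain of ancestors within $Q_0$. They are disjoint and have total measure at most $\frac12\mathfrak m(Q_0)$. We repeat this argument in their children, and then sum over the initial cubes and the grids. The result is
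$$\mathfrak m\big(\{x\in B_{1/2}:\mathsf n(x)\ge2^{n+1}N^2\,l\}\big)\le2^{n-l}M\qquad\text{for all }l\in\mathbb N.\tag{4.9}$$

*Step 2. Iteration over scales.* Fix $x\in B_{1/2}$ and put $\Theta_j=2^{j(n-k-\beta)}\mathfrak m(B_{r_j}(x))$ for $j\ge j_0$. We always have $\Theta_{j+1}\le2^n\Theta_j$.

At scale $j$, choose a cube $Q$ as above, and note that $Q\subset B_{r_j}(x)$. If $Q$ is balanced, Lemma 4.5 provides $i\in\{1,\dots,N\}$ with $\Theta_{j+i}\le\Theta_j$, and we pass to scale $j+i$. Otherwise we pass to scale $j+1$, which happens at most $\mathsf n(x)$ times. Hence
$$\sup_j\Theta_j\le2^{n(N+\mathsf n(x))}\Theta_{j_0},$$
and so $T(x)\le CM2^{n\,\mathsf n(x)}$. By (4.9), the measure in question is at most $CM(M/t)^\delta$ for some $\delta\in(0,1)$. Since $M\ge|B_4|$, the claim follows. ∎

### 4.5. $L^p$-regularity for $\mu<1+\frac2k$

*Proof of Theorem 2.2(a).* Choose $\beta\in(0,1)$ such that $(k+2\beta)(\mu-1)<2$. For $J\ge0$, put
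$$r=2^{-J},\qquad H_J=\frac2{|B_1|}\,r^{-k-2\beta},\qquad E_J=B_{1/2}\cap\big(S\cup\{|a|\ge2H_J\}\big).$$

Let $x\in E_J$ satisfy $T(x)\le r^{-\beta}$. Then the mean of $1+|a|$ over $B_r(x)$ is at most $H_J/2$. So $1+|a|\le H_J$ on at least half of this ball. For $\mathfrak m$-a.e. such $x$, (4.6) yields
$$\int\rho_r(x-y)\,\mathcal D(x,a(y))\,dy\ge cH_J^{1-\mu}.$$
These points therefore have $\mathfrak m$-measure at most $CH_J^{\mu-1}G(r)$. The other points of $E_J$ are controlled by Proposition 4.6. Together with Proposition 4.4, we obtain
$$\mathfrak m(E_J)\le CM(1+J)^22^{-J(2-(k+2\beta)(\mu-1))}+CM^22^{-\beta\delta J}\le CM^22^{-\delta'J}$$
for some $\delta'=\delta'(\mathbb A,\mathscr A,\gamma,\Gamma,\mu)>0$.

Letting $J\to\infty$ shows that $|v^s|(B_{1/2})=0$. If $p>1$ satisfies $(p-1)(k+2\beta)<\delta'$, then
$$\int_{B_{1/2}}|a|^p\,dx\le CM+C\sum_{J\ge0}H_J^{p-1}\,\mathfrak m(E_J)\le CM^2 .$$
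Rescaling completes the proof. ∎

### 4.6. The critical exponent $\mu=1+\frac2k$

*Proof of Theorem 2.2(b).* Suppose that $|v^s|(B_{1/2})>0$. The set where $|v|$ has infinite upper $(n-k)$-density is $\mathscr H^{n-k}$-null [AFP, Thm. 2.56]. By Theorem 3.3, it is also $|v|$-null. Hence, for some $A<\infty$, the set
$$E=\{x\in B_{1/2}:|v|(B_r(x))\le Ar^{n-k}\text{ for all }0<r\le1\}$$
has positive $|v^s|$-measure. Let $\nu$ be the restriction of $|v^s|$ to $E$. From now on, constants may depend on $A$, $M$ and $\nu(E)$.

Let $r=2^{-J}$ with $J\ge2$. The function $\nu_r=\rho_r*\nu$ vanishes outside $B_1$, has integral $\nu(E)$, and is bounded by $Cr^{-k}$. By (4.6) and Proposition 4.4,
$$\int\nu_r\,(1+|a|)^{-2/k}\,dy\le CG(r)\le Cr^2\ell_J^2 .$$
Put $H_J=c_0(r\ell_J)^{-k}$ with a small $c_0>0$ independent of $J$. By Chebyshev's inequality, at least half of the mass of $\nu_r$ lies in $\{1+|a|\ge H_J\}$. The upper bound for $\nu_r$ now gives
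$$\big|B_1\cap\{1+|a|\ge H_J\}\big|\ge c\,r^k.$$

Since $H_{J+1}\ge\frac32H_J$, we have $\sum_{J\geq2}H_J\mathbf 1_{\{t\ge H_J\}}\le3t$ for all $t\geq0$. Therefore
$$3\int_{B_1}(1+|a|)\,dy\ge\sum_{J\ge2}H_J\,\big|B_1\cap\{1+|a|\ge H_J\}\big|\ge c\sum_{J\ge2}\ell_J^{-k}.$$
The last series diverges if $k=1$, and also in the case of $k$-forms. This contradicts $a\in L^1(B_1;W)$. ∎

We close the section with two remarks.

**Remark 4.7 (The role of ellipticity).** The proof of Proposition 4.4 uses only convexity, (1.2) and the upper bound in (1.4). The proof of Proposition 4.6 needs neither bound in (1.4). The exponent $\mu$ enters through (4.6) alone.

**Remark 4.8 (Borderline cases).** For $k\ge2$ and operators other than the exterior derivative, the logarithmic loss in Proposition 4.4 leaves the single exponent $\mu=1+\frac2k$ undecided. For $\mathbb C$-elliptic $\mathbb A$ and $\mu=3$, we prove that $\mathbb Au$ is integrable, but not that $\nabla^mu$ is. For bounded minimizers and the symmetric gradient, the latter is the main result of [BEG]. Finally, Theorem 2.3 shows optimality for each index $k\le n-1$, not for each individual operator.

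## 5. Singular minimizers and the proof of Theorem 2.3

Put $s:=2/(\mu-1)$, so that $0<s<k$.

*Step 1. The integrand.* Fix a unit vector $e_0\in W$, and write $\tau=\tau_0e_0+\tau'$ with $\tau'\perp e_0$. Choose $\vartheta\in C^\infty(\mathbb R)$ with $\vartheta=0$ on $[0,\infty)$, $\vartheta''>0$ on $(-\infty,0)$, and $\vartheta'(t)\to-\infty$ as $t\to-\infty$. Define
$$\Psi(\tau):=1-\tau_0-\vartheta(\tau_0)-\tfrac12|\tau'|^2,\qquad\mathcal K:=\{\Psi>0\}.$$
The set $\mathcal K$ is bounded, convex and contains $0$, and $\nabla\Psi\ne0$ on $\partial\mathcal K$.

The form $\nabla\Psi\otimes\nabla\Psi-\nabla^2\Psi$ is positive definite on $\overline{\mathcal K}$. Indeed, $-\nabla^2\Psi$ degenerates only in the direction $e_0$ and only where $\tau_0\ge0$, and there $\partial_{e_0}\Psi=-1$.

On $\mathcal K$, let $g=-\int_1^{\Psi}t^{-s/2}\,dt$. Then
$$\nabla g=-\Psi^{-s/2}\nabla\Psi,\qquad\nabla^2g=\Psi^{-s/2}\Big(\frac s{2\Psi}\nabla\Psi\otimes\nabla\Psi-\nabla^2\Psi\Big).$$
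It follows that $1+|\nabla g|$ is comparable to $\Psi^{-s/2}$, and that
$$c\Psi^{-s/2}\le\nabla^2g\le C\Psi^{-s/2-1}.$$
Thus $g$ is strictly convex and its gradient blows up at $\partial\mathcal K$. So $\nabla g\colon\mathcal K\to W$ is a diffeomorphism.

Let $f$ be the Legendre transform of $g$ plus a large constant. Then $f$ is smooth, satisfies (1.2), and has $\nabla f=(\nabla g)^{-1}$. Since $1+\frac2s=\mu$, the bounds for $\nabla^2g$ give (1.4). Moreover,
$$f^\infty(z)=\sup_{\tau\in\mathcal K}\tau\cdot z,\qquad f^\infty(e_0)=1 .$$

*Step 2. The fields.* Write points as $(t,y,y')\in\mathbb R\times\mathbb R^k\times\mathbb R^{n-k-1}$. All fields will be independent of $y'$. Contraction with $dt\wedge dy_1\wedge\dots\wedge dy_k$ identifies vector fields in the variables $(t,y)$ isometrically with $k$-forms. Divergence-free fields become closed forms, and gradients become co-closed forms. Let $e_0$ correspond to $\partial_t$.

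Near $t=0$, let $w$ solve
$$w''=-2w^{2k/s-1},\qquad w(0)=1,\quad w'(0)=0,$$
and put $b=w'/w$. On a small ball about the origin, define
$$\sigma:=\nabla\big(t+\tfrac12b(t)|y|^2\big)=\big(1+\tfrac12b'|y|^2,\ by\big).$$
This field is smooth and co-closed. It satisfies $\sigma_0>0$ and
$$\Psi(\sigma)=-\tfrac12(b'+b^2)|y|^2=w^{2k/s-2}|y|^2 .$$
Hence $\sigma\in\mathcal K$ for $y\ne0$, and $\sigma=e_0$ for $y=0$. For $y\neq0$, put
$$a:=\nabla g(\sigma)=w^{s-k}|y|^{-s}\,(1,\ by).$$
Since $s<k$, this field is locally integrable and $|y|^{-s}y\in W^{1,1}_{\rm loc}$. Its distributional divergence is therefore
$$\big((s-k)+(k-s)\big)\,b\,w^{s-k}|y|^{-s}=0 .$$
Consequently,
$$v:=a\,\mathscr L^n+e_0\,\mathscr H^{n-k}|_{\{y=0\}}$$
is a closed $k$-form.

*Step 3. Minimality.* Let $\bar v=v+\mathbb A\varphi=\bar a\mathscr L^n+\bar v^s$ be a competitor. Since $\sigma=\nabla f(a)$ almost everywhere, we have $f(\bar a)\ge f(a)+\sigma\cdot(\bar a-a)$.

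Since $\sigma$ takes values in $\overline{\mathcal K}$, the singular part of $f(\bar v)$ is at least $\sigma\cdot\bar v^s$. For $v$ itself, this is an equality. Hence
$$f(\bar v)(U)-f(v)(U)\ge\int\sigma\cdot d(\mathbb A\varphi)=0,$$
because $\sigma$ is smooth and $\mathbb A^*\sigma=0$.

*Step 4. Symmetric gradients.* For $k=1$, the above construction in the plane gives $v=Du_0$ with $u_0\in BV_{\rm loc}$, and a divergence-free stress. Let $n\ge3$ and $u=\sqrt2\,u_0(x_1,x_2)e_3$.

The map $z\mapsto(z\otimes e_3+e_3\otimes z)/\sqrt2$ embeds $\mathbb R^2$ isometrically into the symmetric trace-free matrices. It sends $Du_0$ to the symmetric gradient of $u$, and it sends the stress to a divergence-free matrix field. We carry out Step 1 in the relevant matrix space, with $e_0$ replaced by its image. Step 3 then applies unchanged. ∎

## 6. Appendix: $\mathbb C$-elliptic operators

For the following fact and its consequences for $BV^{\mathbb A}$, see Arroyo-Rabasa [AR]. We include a short proof.

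**Lemma 6.1.** *If $\mathbb A$ is $\mathbb C$-elliptic and (1.3) holds, then $\mathscr A$ has index $1$.*

*Proof.* Fix $w\ne0$. By injectivity of the complex symbol,
$$Z:=\{[\xi]\in\mathbb{CP}^{n-1}:w\in\operatorname{im}\mathbb A(\xi)\}$$
is the algebraic set on which the matrix $(\mathbb A(\xi)\,|\,w)$ has rank at most $\dim V$. For $[\xi]\in Z$, let $z(\xi)$ be the unique solution of $\mathbb A(\xi)z=w$.

For every linear form $L$, Cramer's rule shows that $L(\xi)^mz(\xi)$ is a regular function on $Z$. It is thus constant on each irreducible component. A component of positive dimension meets the hyperplane $\{L=0\}$, so the constant vanishes on such a component. As $L$ is arbitrary, we would get $z=0$ there, and hence $w=0$.

Therefore $Z$ is finite. By (1.3), the real zeros of $\xi\mapsto\mathscr A(\xi)w$ lie on finitely many lines. Some real hyperplane meets these lines only at the origin. ∎

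*Proof of Corollary 2.4.* By [VS], there is an operator $\mathscr A$ with (1.3), and then $\mathscr A\mathbb Au=0$. The index is $1$ in the $\mathbb C$-elliptic case, at most $n-1$ in the canceling case, and at most $n$ in general. Now apply Theorem 2.2. For elliptic $\mathbb A$ and $1<p<\infty$, interior Calderón–Zygmund estimates show that $\mathbb Au\in L^p_{\rm loc}$ implies $u\in W^{m,p}_{\rm loc}$. ∎

## References

[ADHR] A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler. Dimensional estimates and rectifiability for measures satisfying linear PDE constraints. *Geom. Funct. Anal.* 29 (2019).

[AFP] L. Ambrosio, N. Fusco, D. Pallara. *Functions of Bounded Variation and Free Discontinuity Problems.* Oxford University Press, 2000.

[An] G. Anzellotti. Pairings between measures and bounded functions and compensated compactness. *Ann. Mat. Pura Appl.* 135 (1983).

[AR] A. Arroyo-Rabasa. Complex-ellipticity, dimensional estimates and plane wave rigidity in $BV^{\mathbb A}$. arXiv:2606.12061.

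[ASW] R. Ayoush, D. Stolyarov, M. Wojciechowski. Sobolev martingales. *Rev. Mat. Iberoam.* 37 (2021).

[BDG] D. Breit, L. Diening, F. Gmeineder. On the trace operator for functions of bounded $\mathbb A$-variation. *Anal. PDE* 13 (2020).

[BEG] L. Beck, F. Eitler, F. Gmeineder. Gradient integrability for bounded BD-minimizers. arXiv preprint, 2024.

[Bi] M. Bildhauer. A priori gradient estimates for bounded generalized solutions of a class of variational problems with linear growth. *J. Convex Anal.* 9 (2002).

[BS] L. Beck, T. Schmidt. On the Dirichlet problem for variational integrals in BV. *J. Reine Angew. Math.* 674 (2013).

[EL] F. Eitler, P. Lewintan. On $BV^{\mathbb A}$-minimisers in two dimensions. arXiv:2508.10508.

[FGN] L. Fussangel, F. Gmeineder, H. T. Nguyen. Gradient integrability and absolute continuity for the Dirichlet problem on BV. arXiv:2612.39724.

[GK] F. Gmeineder, J. Kristensen. Sobolev regularity for convex functionals on BD. *Calc. Var. Partial Differential Equations* 58 (2019).

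[Gm1] F. Gmeineder. The regularity of minima for the Dirichlet problem on BD. *Arch. Ration. Mech. Anal.* 237 (2020).

[Gm2] F. Gmeineder. The sharp ellipticity threshold for $W^{1,1}$-regularity. arXiv:2609.29826.

[Hö] L. Hörmander. *The Analysis of Linear Partial Differential Operators I.* Springer, 1983.

[ILR] C. Irving, Z. Li, B. Raiţă. Partial regularity for $\mathscr A$-quasiconvex variational problems of linear growth. arXiv:2604.07538.

[Or] D. Ornstein. A non-inequality for differential operators in the $L_1$ norm. *Arch. Ration. Mech. Anal.* 11 (1962).

[Ra] B. Raiţă. Potentials for $\mathcal A$-quasiconvexity. *Calc. Var. Partial Differential Equations* 58 (2019).

[RW] M. Roginskaya, M. Wojciechowski. Singularity of vector valued measures in terms of Fourier transform. *J. Fourier Anal. Appl.* 12 (2006).

[VS] J. Van Schaftingen. Limiting Sobolev inequalities for vector fields and canceling linear differential operators. *J. Eur. Math. Soc.* 15 (2013).

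[Wo] P. Wozniak. $\mathbb C$-elliptic operators and $W^{1,1}$-regularity for linear growth functionals. arXiv:2010.07677.
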